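\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\HO}{\mathrm{H}\Omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\db}{\bar\partial}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
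\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\id}{id}

\title{The derived invariance of the Barannikov--Kontsevich Frobenius manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that projective Calabi--Yau manifolds with equivalent derived categories have isomorphic Barannikov--Kontsevich Frobenius manifolds and quasi-isomorphic Batalin--Vilkovisky algebras of polyvector fields. This holds in every dimension, on the whole extended moduli space, and also when the two categories are twisted by Brauer classes. To obtain it, we first define the deformations of a complex of vector bundles along polyvector fields of arbitrary degree. We then show that the Mukai class of a complex which deforms remains in Barannikov's semi-infinite Hodge filtration, to all orders. We end with applications to flops and to multiple mirrors.
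\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The Dolbeault complex $\PV(X)$ of polyvector fields on a Calabi--Yau manifold $X$ is a differential graded \emph{Batalin--Vilkovisky algebra}, or dg BV-algebra. From it, S.~Barannikov and M.~Kontsevich \cite{BK98} built a formal \emph{Frobenius manifold} on
$$\HT(X):=H^\bullet(X,\Lambda^\bullet T_X)\ ,$$
which is meant to be the mirror image of big quantum cohomology. G.C.~Drummond-Cole and B.~Vallette \cite{DCV13} explained this structure by homotopy transfer along the minimal model of the BV operad. They proposed to compare the dg BV-algebras of Mirror Symmetry up to homotopy.

In the homological form of Mirror Symmetry \cite{Kon95}, however, the manifold $X$ enters only through its derived category $\Db(X)$, and this category does not determine $X$. Distinct Calabi--Yau manifolds with equivalent, or twisted equivalent, derived categories arise from
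\begin{itemize}
\item[$\diamond$] \textsc{Birational geometry:} standard flops \cite{BO95},
\item[$\diamond$] \textsc{Toric geometry:} the multiple mirrors of a complete intersection \cite{FK17},
\item[$\diamond$] \textsc{Projective duality:} Pfaffian--Grassmannian threefolds \cite{BC09}, double spinor fivefolds \cite{Man19},
\item[$\diamond$] \textsc{Moduli of sheaves:} dual abelian varieties \cite{Huy06}, Lagrangian fibrations \cite{ADM16}.
\end{itemize}
The two forms of Mirror Symmetry can therefore agree only if the Frobenius manifold, and the homotopy type of the BV-algebra behind it, depend on nothing more than the derived category. This has been expected since \cite{BK98, Bar99}, where $\HT(X)$ is thought of as the moduli space of $A_\infty$-deformations of $\Db(X)$. Our main result establishes it, and shows in addition that twisting by a Brauer class makes no difference.

\begin{thmintro}[\ref{thm:Main}]
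Let $X$ and $Y$ be projective Calabi--Yau manifolds with Brauer classes $\beta_X$ and $\beta_Y$. If $\Db(X,\beta_X)\simeq\Db(Y,\beta_Y)$, then, for a suitable scaling of the volume forms, the Barannikov--Kontsevich Frobenius manifolds of $X$ and $Y$ are isomorphic.
\end{thmintro}

In the untwisted case, the isomorphism can be taken to be the usual cohomological Fourier--Mukai transform, see Proposition~\ref{prop:Mukai}. So this linear map preserves the correlators of every length.

\smallskip

Two parts of this statement were known. The correlators of length three at the origin form the algebra $\HT(X)$. Its derived invariance, together with its action on Hodge cohomology, follows from the proof of C\u{a}ld\u{a}raru's conjecture by D.~Calaque, C.~Rossi and M.~Van den Bergh \cite{CRVdB12}, see also \cite{MS09}. Along deformations of the complex structure, J.~Tu \cite{Tu24} compared the categorical and the classical variations of Hodge structure, as required in \cite{GPS15}. Neither result reaches the longer correlators with arbitrary insertions, which involve the directions $H^q(X,\Lambda^pT_X)$ to all orders. Deformations of Fourier--Mukai kernels were studied by Y.~Toda \cite{Tod09} at first order in degree two, and by D.~Arinkin, J.~Block and T.~Pantev \cite{ABP13} along deformation quantizations. We follow their idea of deforming the kernel, now in all degrees, and we keep track of its periods.

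\smallskip

This is done by the next theorem, which makes no assumption on the canonical bundle. To a bounded complex $E$ of holomorphic vector bundles, we attach a closed form $\Theta(E)$, which represents its Mukai vector up to a normalization.

\begin{thmintro}[\ref{thm:Hodge}]
Let $E$ be a bounded complex of holomorphic vector bundles on a compact K\"ahler manifold. If $E$ deforms along a Maurer--Cartan element $\gamma$ of the Lie algebra of polyvector fields, then the class of $\Theta(E)$ belongs to the semi-infinite Hodge filtration $\E_\gamma$.
\end{thmintro}

For deformations of the complex structure, this is the fact that Chern classes stay of Hodge type, which underlies the semiregularity theorems \cite{BF03, Pri24}; see \cite{Per26} for a categorical version. The proof combines the formality morphisms of M.~Kontsevich \cite{Kon03} and B.~Shoikhet \cite{Sho03}, T.~Willwacher's theorem \cite{Wil11} that the latter respects the Connes differential, and M.~Kapranov's description of jets on a K\"ahler manifold \cite{Kap99}. The closest earlier statement is the theorem of A.~Cattaneo, G.~Felder and T.~Willwacher \cite{CFW11} on the compatibility of the character map of a real Poisson manifold with the Gauss--Manin connection. They prove it with new configuration space integrals. We avoid these by promoting the deformation parameter to a coordinate, in the manner of N.~Katz and T.~Oda \cite{KO68}, an argument which applies to polyvector fields of all degrees at once.

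\smallskip

J.~Cirici and G.~Horel \cite{CH23} have shown that the hypercommutative algebra $\PV(X)$ is formal. With their result, the main theorem lifts to the chain level.

\begin{thmintro}[\ref{thm:BV}]
Under the hypotheses of the main theorem, the dg BV-algebras $\PV(X)$ and $\PV(Y)$ are connected by a zig-zag of quasi-isomorphisms.
\end{thmintro}

Let us state the limits of this work. It concerns genus zero only. It compares the Frobenius manifolds of two varieties directly, and does not identify them with one built from cyclic homology, as in \cite{Tak15}. Finally, it gives birational invariance only for those birational pairs which are known to be derived equivalent; we do not prove it in general.

\smallskip

Section~1 recalls how generalized periods encode the Frobenius manifold. Section~2 collects what we need from the formality theorems and defines a Chern character on the formal disk. Section~3 introduces the deformations of a complex along polyvector fields, with their obstruction theory. The theorem on the Mukai class is proved in Section~4. Section~5 applies it to Fourier--Mukai kernels and draws the consequences.

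We work over $\CC$, with cohomological degrees and the Koszul sign rule. All commutators are graded. A \emph{Calabi--Yau manifold} is a connected smooth projective variety with trivial canonical bundle. Equivalences of derived categories are exact and $\CC$-linear. Our references for Fourier--Mukai transforms and for twisted sheaves are \cite{Huy06} and \cite{Cal00}.

\section{Recollection on generalized periods}

This section fixes our notation for the constructions of \cite{BK98, Bar01}. The point to retain is Proposition~\ref{prop:J}: the Frobenius manifold can be read from a family of subspaces of a fixed cohomology group.

\subsection{The semi-infinite Hodge filtration}

Let $P$ be a compact K\"ahler manifold. We consider
$$\PV(P):=\bigoplus_{p,q}\Omega^{0,q}(P,\Lambda^pT_P)\qquad\text{and}\qquad \A(P):=\bigoplus_{p,q}\Omega^{p,q}(P)\ ,$$
graded by $p+q$ and by $q-p$ respectively. Their $\db$-cohomologies are written $\HT(P)$ and $\HO(P)$. Contraction $a\mapsto\iota_a$ is a morphism of graded algebras $\PV(P)\to\End\A(P)$. The Lie derivative and the symmetric form of the Schouten bracket are defined by
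$$L_a:=[\partial,\iota_a]\qquad\text{and}\qquad \iota_{\la a,b\ra}:=[L_a,\iota_b]\ .$$

Let $u$ be a variable of degree $2$ and put $D:=\db+u\partial$. We identify $\HO(P)$ with the harmonic forms. We denote by $\pi$ the harmonic projection and by $h$ the composite of $\db^*$ with the Green operator. The K\"ahler identities give $\pi D=0$ and $[D,h]=\id-\pi$. So $\pi$ computes the $D$-cohomology of $\A(P)[u]$ and of $\A(P)[u^{\pm1}]$.

\begin{defi}
A \emph{test algebra} is a quotient $R=S(W)/(W)^{N+1}$ of the free graded commutative algebra on a finite dimensional graded vector space $W$. Its maximal ideal is written $\m$. A \emph{Maurer--Cartan element} over $R$ is an element $\gamma\in\PV(P)\otimes\m$ of degree $2$ such that $\db\gamma+\frac12\la\gamma,\gamma\ra=0$.
\end{defi}

For such an element, expanding the conjugation into iterated commutators gives
\begin{equation}\label{eq:Conj}
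e^{-\iota_\gamma/u}\,D\,e^{\iota_\gamma/u}=\db+L_\gamma+u\partial=:D_\gamma\ .
\end{equation}

\begin{defi}
The \emph{semi-infinite Hodge filtration} at $\gamma$ is the $R[u]$-module
$$\E_\gamma:=\big\{\pi(e^{\iota_\gamma/u}x)\ \big|\ x\in\A(P)\otimes R[u],\ D_\gamma x=0\big\}\ \subset\ \HO(P)\otimes R[u^{\pm1}]\ .$$
\end{defi}

\subsection{The Barannikov--Kontsevich Frobenius manifold}\label{subsec:BK}

Let $X$ be a Calabi--Yau manifold of dimension $n$, with a K\"ahler metric and a holomorphic volume form $\Omega$. We identify $\PV(X)$ with $\A(X)$ by $a\mapsto\iota_a\Omega$, which lowers degrees by $n$. Then $\iota_b$ becomes the multiplication by $b$, and $\partial$ becomes the BV-operator $\Delta$. The trace
$$\varepsilon(a):=\int_X\iota_a\Omega\wedge\Omega$$
is supported on the line $\HT^{2n}(X)$, and it makes $\HT(X)$ a Frobenius algebra by Serre duality. Multiplying $\Omega$ by a constant $c$ multiplies $\varepsilon$ by $c^2$ and leaves $\Delta$, $\pi$ and $h$ unchanged.

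Let $\{e_i\}$ be a bihomogeneous basis of $\HT(X)$, let $t^i$ be a variable of degree $2-|e_i|$, and put $t:=\sum t^ie_i$ and $\partial_i:=\partial/\partial t^i$. The power series $\gamma$ defined by $\gamma=t-\frac12h\la\gamma,\gamma\ra$ solves the Maurer--Cartan equation, and $\gamma-t$ lies in the image of $\Delta$, see \cite{BK98, Man99}. In particular $\Delta\gamma=0$ and $\pi(\gamma)=t$. Substituting an element $s\in\HT(X)\otimes\m$ of degree $2$ for $t$ gives a Maurer--Cartan element $\gamma(s)$ over a test algebra.

\begin{defi}[\cite{BK98}]
The \emph{Barannikov--Kontsevich Frobenius manifold} of $(X,\Omega)$ is the graded formal manifold with flat coordinates $t^i$, unit $1$, constant metric $\varepsilon(ab)$, and product $e_i\circ e_j=\sum c_{ij}^k(t)e_k$, where
$$\partial_i\gamma\cdot\partial_j\gamma=\sum_k c_{ij}^k\,\partial_k\gamma$$
holds in the cohomology of $\db+\la\gamma,-\ra$.
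\end{defi}

The \emph{generalized period} is the series
$$J(t):=\pi(e^{\gamma/u})=1+t\,u^{-1}+J_2(t)\,u^{-2}+\cdots\ .$$

\begin{prop}[\cite{Bar01}]\label{prop:J}
Let $R$ be a test algebra and let $s\in\HT(X)\otimes\m$ have degree $2$.
\begin{enumerate}
\item The $R[u]$-module $\E_{\gamma(s)}$ is generated by the elements $u\,\partial_iJ(s)$.
\item The period $J(s)$ is the only element of $\E_{\gamma(s)}$ of the form $1+O(u^{-1})$.
\item The product is given by $e_i\circ e_j=\partial_i\partial_jJ_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\Delta\gamma=0$, we have $D_\gamma=\db+\la\gamma,-\ra+u\Delta$ and $D_\gamma1=0$. Hence $J(s)\in\E_{\gamma(s)}$. Differentiating $De^{\gamma/u}=0$ once and twice shows that the elements
$$\partial_i\gamma\qquad\text{and}\qquad\partial_i\gamma\cdot\partial_j\gamma+u\,\partial_i\partial_j\gamma$$
are $D_\gamma$-closed. The chain map $\HT(X)\otimes R[u]\to(\PV(X)\otimes R[u],D_{\gamma(s)})$ which sends $e_i$ to $\partial_i\gamma(s)$ is a quasi-isomorphism modulo the nilpotent ideal $\m$, so it is a quasi-isomorphism. This proves (1).

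We have $u\,\partial_iJ=e_i+O(u^{-1})$. So, for polynomials $r^i\in R[u]$ which are not all zero, the highest power of $u$ occurring in $\sum r^i\,u\,\partial_iJ(s)$ is the highest one occurring in the $r^i$. In particular, no non-zero element of $\E_{\gamma(s)}$ is $O(u^{-1})$. This proves (2).

For (3), we work modulo an arbitrary power of the ideal $(t^i)$. The second closed element above is cohomologous to a sum $\sum r^k(u)\,\partial_k\gamma$, and setting $u=0$ gives $r^k(0)=c_{ij}^k$. Therefore $u^2\partial_i\partial_jJ=\sum r^k\,u\,\partial_kJ$. The left-hand side is $\partial_i\partial_jJ_2+O(u^{-1})$. So the $r^k$ are independent of $u$, and (3) follows.
\end{proof}

Consequently, a degree-preserving linear isomorphism $\psi:\HT(X)\to\HT(Y)$ is an isomorphism of Frobenius manifolds as soon as
\begin{equation}\label{eq:Iso}
\psi J_X(t)=J_Y(\psi t)\qquad\text{and}\qquad\varepsilon_Y\circ\psi=\varepsilon_X\ .
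\end{equation}

\section{The Chern character on the formal disk}

Here we state the local formality theorems in the form used below. We then apply them to the Hochschild cycle of a Maurer--Cartan matrix.

\subsection{The formality morphisms}

Let $O$ be either $\CC[[y^1,\ldots,y^d]]$ or $\CC[\tau][[y^1,\ldots,y^d]]$. In the second case $\tau$ counts as one of the coordinates. Tensor products are completed with respect to the $y^i$. We use the following objects.
\begin{itemize}
\item[$\diamond$] The graded Lie algebra $T(O)$ of polyvector fields, with $p$-vectors in degree $p-1$. It acts by $L_a=[d,\iota_a]$ on the forms $\Omega(O)$, where $k$-forms have degree $-k$.
\item[$\diamond$] The dg Lie algebra $\mathcal D(O)$ of normalized polydifferential Hochschild cochains. It acts, by operators also written $L$, on the normalized Hochschild chains $C(O)$, where $a_0[a_1|\cdots|a_k]$ has degree $-k$.
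\end{itemize}
Normalized means that a cochain vanishes when one of its arguments is a constant, and that a chain vanishes when one of $a_1,\ldots,a_k$ is a constant. We write $\mu$ for the product of $O$ and $B$ for the Connes differential.

\begin{thm}[\cite{Kon03, Sho03, Dol06, Wil11}]\label{thm:Formality}
There are an $L_\infty$-morphism $\{\U_k\}_{k\ge1}$ from $T(O)$ to $\mathcal D(O)$ and a morphism $\{\V_k\}_{k\ge0}$ of $L_\infty$-modules over $T(O)$ from $C(O)$ to $\Omega(O)$ with the following properties.
\begin{enumerate}
\item[(a)] The maps $\U_1$ and $\V_0$ are the Hochschild--Kostant--Rosenberg maps.
\item[(b)] Each $\V_k$ intertwines $B$ with the de Rham differential $d$.
\item[(c)] For $k\ge2$, the map $\U_k$ vanishes if all its arguments are vector fields, or if one of them is a linear vector field. For $k\ge1$, the map $\V_k$ vanishes if one of its polyvector arguments is a linear vector field.
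\item[(d)] The maps $\U_k$ and $\V_k$ are sums over graphs, with weights independent of the number of coordinates. Each graph gives a product of partial derivatives of the arguments, in which every derivative is contracted either with an index of a polyvector field or, for $\V_k$, with the differential of a coordinate.
\end{enumerate}
\end{thm}

Property (b) is the main theorem of \cite{Wil11}. Property (c) is found in \cite[Section~7]{Kon03} and in \cite{Dol06}. Our sign conventions are those of \cite[Section~1]{CFW11}. We use two consequences of (d).
\begin{enumerate}
\item[(d$_1$)] The maps $\U_k$ and $\V_k$ are equivariant under $GL_d$ and under Lie derivatives along affine vector fields.
\item[(d$_2$)] If no polyvector argument involves $\partial/\partial\tau$, then $\U_k$ is computed by treating $\tau$ as a parameter. The same holds for $\V_k$ modulo $d\tau$.
\end{enumerate}

\subsection{Maurer--Cartan matrices}\label{subsec:Local}

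Let $(\Lambda,d_\Lambda)$ be a dg commutative algebra concentrated in finitely many degrees. Let $\Xi\in\Lambda\otimes T(O)$ be an element of degree $1$, with coefficients in a nilpotent ideal, such that $d_\Lambda\Xi+\frac12[\Xi,\Xi]=0$. We put
$$m:=\mu+\sum_{k\ge1}\frac1{k!}\,\U_k(\Xi,\ldots,\Xi)\qquad\text{and}\qquad \V^\Xi:=\sum_{k\ge0}\frac1{k!}\,\V_k(\Xi,\ldots,\Xi;-)\ .$$
These sums are finite. The $L_\infty$-relations and (b) say that $d_\Lambda+m$ is a strictly unital curved $A_\infty$-structure on $\Lambda\otimes O$, and that
\begin{equation}\label{eq:V}
\V^\Xi\,(d_\Lambda+L_m)=(d_\Lambda+L_\Xi)\,\V^\Xi\ ,\qquad \V^\Xi B=d\,\V^\Xi\ .
\end{equation}

Let $E$ be a finite dimensional graded vector space. Tensoring the components $m_k$ of $m$ with the product of matrices gives a curved $A_\infty$-structure on $\Lambda\otimes O\otimes\End E$. The \emph{curvature} of an element $\alpha$ of degree $1$ in this algebra is the finite sum
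$$F(\alpha):=d_\Lambda\alpha+\sum_{k\ge0}m_k(\alpha,\ldots,\alpha)\ .$$
The signs are those of the bar construction, where $\alpha$ has degree $0$. They are normalized so that $F(\alpha)=d_\Lambda\alpha+\Xi(\alpha)+\alpha^2$ when $\Xi$ is a vector field; in that case $m=\mu+\Xi$ by (c). The $A_\infty$-relations give the Bianchi identity: $F(\alpha)$ is killed by the twisted differential, which is the linearization of $F$ at $\alpha$.

The supertrace sends a Hochschild chain of matrices to the signed sum of the chains of their entries along closed paths of indices. It is a morphism of Hochschild complexes. We put
$$c(\alpha):=\sum_{k\ge0}\str\big(1[\underbrace{\alpha|\cdots|\alpha}_{k}]\big)\ \in\ \Lambda\otimes C(O)\ .$$
The $k^{\text{th}}$ term has coefficients of degree $k$ in $\Lambda$, so this sum is finite.

\begin{defi}
The \emph{Chern character} of $\alpha$ is the element $\ch_\Xi(\alpha):=\V^\Xi(c(\alpha))$ of degree $0$ in $\Lambda\otimes\Omega(O)$.
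\end{defi}

By (a), its first term is $\V_0(c(\alpha))=\str\exp(\pm d\alpha)$, with a universal sign which plays no role.

\begin{lemma}\label{lem:Cycle}
If $F(\alpha)=0$, then $\ch_\Xi(\alpha)$ is killed by $d$ and by $d_\Lambda+L_\Xi$.
\end{lemma}

\begin{proof}
By \eqref{eq:V}, it suffices to show that $c(\alpha)$ is killed by $B$ and by $d_\Lambda+L_m$. The operator $B$ moves the initial entry $1$ into a normalized position, so $Bc(\alpha)=0$.

Now apply $d_\Lambda+L_m$ to $\sum 1[\alpha|\cdots|\alpha]$, before taking the supertrace. The terms where the operation does not involve the initial entry add up to
$$\pm\sum 1[\alpha|\cdots|F(\alpha)|\cdots|\alpha]=0\ .$$
The cochain $m-\mu$ is normalized, so the only other terms come from the products $1\cdot\alpha$ and $\alpha\cdot1$. They give the same chain $\alpha[\alpha|\cdots|\alpha]$ with opposite signs.
\end{proof}

\section{Deforming a complex along polyvector fields}

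We now place the preceding construction in the tangent spaces of a compact K\"ahler manifold $P$. This leads to the notion of a deformation of a complex along a Maurer--Cartan element, and to its obstruction theory.

We fix a bounded complex $(E,\delta)$ of holomorphic vector bundles on $P$, with Hermitian metrics. We allow $E$ to be \emph{twisted} by a \v{C}ech $2$-cocycle with values in the roots of unity. Metrics and Chern connections still make sense in this case, and $\End E$ is an ordinary bundle, so nothing below changes. The complex $(\Omega^{0,\bullet}(P,\End E),\db+[\delta,-])$ computes $\Ext^\bullet(E,E)$.

\subsection{Taylor expansions}

Let $\widehat\Oo:=\prod_kS^kT_P^*$ be the holomorphic bundle of formal functions on the tangent spaces. Holomorphic coordinates $z^i$ on $P$ induce fibre coordinates $y^i$. The bundles of formal polyvector fields and of formal differential forms on the tangent spaces are $\widehat\Oo\otimes\Lambda^\bullet T_P$ and $\widehat\Oo\otimes\Lambda^\bullet T_P^*$.

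Let $N$ be a Hermitian holomorphic bundle and let $\nabla$ be the $(1,0)$-part of the Chern connections. It has no curvature, and it has no torsion on $T_P$ because the metric is K\"ahler. So the iterated covariant derivatives $\nabla^k$ are symmetric. We call an element of $\Omega^{0,\bullet}(P,\widehat\Oo\otimes N)$ \emph{horizontal} if it is killed by the local operators
$$G_i:=\nabla_{\partial/\partial z^i}-\frac{\partial}{\partial y^i}\ .$$
A horizontal element is determined by its value $x$ at $y=0$. It is then the Taylor series
$$j(x):=\sum_{k\ge0}\frac1{k!}\,(\nabla^kx)(y,\ldots,y)\ .$$

In holomorphic frames, $G_i$ is the sum of $\partial/\partial z^i$ acting on the coefficients, of the Lie derivative along an affine vector field in the $y^i$, and, in the presence of $E$, of the action of its connection matrix. It therefore acts by derivations on all the fibrewise operations that we use. This includes $\U_k$ and $\V_k$, by (d$_1$). By evaluating at $y=0$, we see that $j$ respects products and contractions, and that $j\partial=d\,j$. So it respects Lie derivatives and brackets as well.

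On $\widehat\Oo\otimes E$, we have $[G_i,\db]=\rho_i+\rho_i^E$, where $\rho_i$ and $\rho_i^E$ are components of the curvatures of $T_P$ and $E$. Here $\rho_i$ is a $(0,1)$-form with values in linear vector fields, and $\rho_i^E$ is a $\db$-closed $(0,1)$-form with values in $\End E$, independent of $y$.

\begin{lemma}[\cite{Kap99}]\label{lem:Kapranov}
There are a form $\xi\in\Omega^{0,1}(P,\widehat\Oo\otimes T_P)$ vanishing to order two at $y=0$, and a form $\eta\in\Omega^{0,1}(P,\widehat\Oo\otimes\End E)$ vanishing at $y=0$, such that:
\begin{enumerate}
\item $G_i\xi=-\rho_i$ and $G_i\eta=-\rho_i^E$;
\item $j\db=(\db+L_\xi)\,j$ on polyvector fields and on forms, and $j\db=(\db+\xi+[\eta,-])\,j$ on $\End E$;
\item the operators $\db+\xi$ on $\widehat\Oo$ and $\db+\xi+\alpha_0$ on $\widehat\Oo\otimes E$ square to zero, where $\alpha_0:=\eta+j(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
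The map $j$ identifies, smoothly, the bundle of infinite jets of holomorphic functions with the bundle of algebras $\widehat\Oo$. It identifies the jets of holomorphic sections of $E$ with the module $\widehat\Oo\otimes E$. Jet bundles are holomorphic. We transport their Dolbeault operators, which are characterized by the fact that they kill $j(e)$ for every local holomorphic section $e$. By the Leibniz rule, they have the form $\db+\xi$ and $\db+\xi+\eta$. They square to zero, and $j(\delta)$ is a holomorphic differential on the jets of $E$. This gives (3).

If $e$ and $f$ are holomorphic, then so are the constant term of $j(e)$ and the terms of order at most one of $j(f)$. This gives the orders of vanishing. The commutator of $G_i$ with a transported Dolbeault operator is linear over smooth functions and kills the jets of holomorphic sections. So it is zero, which is (1). Finally, (1) implies that both sides of each equality in (2) produce horizontal elements, and these agree at $y=0$.
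\end{proof}

\subsection{Deformations}

Let $\gamma$ be a Maurer--Cartan element over a test algebra $R$. Over a chart $Q\subset P$ with a holomorphic frame of $E$, we apply Section~\ref{subsec:Local} to
$$\Lambda:=(\Omega^{0,\bullet}(Q)\otimes R,\db)\qquad\text{and}\qquad\Xi:=\xi+j(\gamma)\ .$$
We view $j(\gamma)$ in $\Lambda\otimes T(O)$ through the degree shift, so that its action on forms is $[d,\iota_{j(\gamma)}]$. By Lemma~\ref{lem:Kapranov}, $\Xi$ solves the Maurer--Cartan equation. Its coefficients lie in the nilpotent ideal generated by $\m$ and by the forms of positive degree.

Changes of charts and frames act by linear substitutions of the $y^i$ and by conjugation of matrices, with holomorphic coefficients. So, by (d$_1$), the curvature and the Chern character of a global element $\alpha$ are globally defined. We consider the elements
$$\alpha=\alpha_0+j(a)\ ,\qquad\text{where } a\in\Omega^{0,\bullet}(P,\End E)\otimes\m \text{ has degree } 1\ .$$

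\begin{lemma}\label{lem:Horizontal}
The elements $F(\alpha)$ and $\ch_\Xi(\alpha)$ are horizontal.
\end{lemma}

\begin{proof}
We have $G_i\Xi=-\rho_i$, which is a linear vector field, and $G_i\alpha=-\rho_i^E$, whose entries are constants in $O$. By (d$_1$) and (c), it follows that $G_im=-\rho_i$ and that $G_i$ commutes with $\V^\Xi$.

Each term of $G_ic(\alpha)$ has a constant in a normalized position. Hence $G_ic(\alpha)=0$ and $G_i\ch_\Xi(\alpha)=0$.

Since $m-\mu$ is normalized, the argument $\rho_i^E$ survives only in the product $\mu$. Therefore
$$G_i\sum_km_k(\alpha,\ldots,\alpha)=-\rho_i(\alpha)-[\rho_i^E,\alpha]\ .$$
On the other hand, $G_i\db\alpha=\db G_i\alpha+[G_i,\db]\alpha=\rho_i(\alpha)+[\rho_i^E,\alpha]$. These two expressions add up to zero.
\end{proof}

So $F(\alpha)=j(f(\gamma,a))$ for a unique element $f(\gamma,a)$ of degree $2$. It lies in $\Omega^{0,\bullet}(P,\End E)\otimes\m$ by Lemma~\ref{lem:Kapranov}~(3).

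\begin{defi}
A \emph{deformation of $E$ along $\gamma$} is an element $a$ as above such that $f(\gamma,a)=0$.
\end{defi}

\subsection{Obstructions}

Let $b\in\PV(P)$ be homogeneous and $\db$-closed, and let $\epsilon$ have degree $2-|b|$. Over $\CC[\epsilon]/(\epsilon^2)$, we define $\chi(b)$ by $f(\epsilon b,0)=\epsilon\,\chi(b)$. Thus $j(\epsilon\,\chi(b))$ is obtained by evaluating the cochain $\sum_k\frac1{k!}\,\U_{k+1}(j(\epsilon b),\xi,\ldots,\xi)$ on copies of $\alpha_0$. In particular, $\chi$ is linear and preserves degrees.

\begin{lemma}\label{lem:Obstruction}
Let $R'\to R$ be a surjection of test algebras whose kernel $I$ is killed by the maximal ideal of $R'$. Let $\gamma$ be a Maurer--Cartan element over $R'$, and let $a$ be an element over $R'$ whose reduction to $R$ is a deformation.
\begin{enumerate}
\item The element $f(\gamma,a)$ is a cocycle in $\Omega^{0,\bullet}(P,\End E)\otimes I$.
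\item For a $\db$-closed $\sigma\in\PV(P)\otimes I$ of degree $2$ and for $x\in\Omega^{0,\bullet}(P,\End E)\otimes I$ of degree $1$, we have
$$f(\gamma+\sigma,a+x)=f(\gamma,a)+\chi(\sigma)+\db x+[\delta,x]\ .$$
\end{enumerate}
\end{lemma}

\begin{proof}
In a multilinear expression where one argument has coefficients in $I$, the other arguments may be reduced modulo the maximal ideal. This replaces $\Xi$ by $\xi$ and $\alpha$ by $\alpha_0$. The twisted differential then becomes $\db+\xi+[\alpha_0,-]$, which corresponds to $\db+[\delta,-]$ under $j$ by Lemma~\ref{lem:Kapranov}~(2). So (1) is the Bianchi identity, and (2) is the first order expansion of $F$, which is exact since $I^2=0$.
\end{proof}

In particular, $\chi(b)$ is a cocycle. Its class in $\Ext^{|b|}(E,E)$ vanishes if and only if $E$ deforms along $\epsilon b$.

\section{The Mukai class and the Hodge filtration}

The purpose of this section is to follow the Chern character along a deformation. It is closed for the twisted differential by construction, and we have to show that its period does not move.

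\begin{defi}
The \emph{Mukai form} $\Theta=\Theta(E)\in\A(P)$ is defined by $j(\Theta)=\ch_\xi(\alpha_0)$.
\end{defi}

It exists by Lemma~\ref{lem:Horizontal}, and it is killed by $\partial$ and by $\db$ by Lemma~\ref{lem:Cycle}. It has degree $0$, so it is a sum of forms of type $(k,k)$. The name is justified in Section~\ref{subsec:Explicit}.

\begin{thm}\label{thm:Hodge}
Let $\gamma$ be a Maurer--Cartan element over a test algebra $R$, and suppose that $E$ deforms along $\gamma$. Then there is an element $\Theta_\gamma\in\A(P)\otimes R$ such that
$$e^{\iota_\gamma/u}\,\Theta_\gamma-\Theta$$
is $D$-exact in $\A(P)\otimes R[u^{\pm1}]$. In particular, $\pi(\Theta)\in\E_\gamma$.
\end{thm}

\begin{proof}
Let $a$ be a deformation of $E$ along $\gamma$. Multiplying the generators of $R$ by a variable $\tau$ of degree $0$ defines a morphism of algebras $R\to R[\tau]$. Let $\gamma_\tau$ and $a_\tau$ be the images of $\gamma$ and $a$. They vanish at $\tau=0$, and they are equal to $\gamma$ and $a$ at $\tau=1$. With $\tau$ as a parameter, $\gamma_\tau$ is a Maurer--Cartan element and $f(\gamma_\tau,a_\tau)=0$.

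We now regard $\tau$ as a coordinate. This means that we keep $\Lambda=\Omega^{0,\bullet}(Q)\otimes R$, that we take $O=\CC[\tau][[y^1,\ldots,y^d]]$, and that we apply Section~\ref{subsec:Local} to
$$\Xi:=\xi+j(\gamma_\tau)\qquad\text{and}\qquad\alpha:=\alpha_0+j(a_\tau)\ .$$
The element $\Xi$ does not involve $\partial/\partial\tau$. So it is still a Maurer--Cartan element and, by (d$_2$), we still have $F(\alpha)=0$. The Chern character, on the other hand, acquires a component along $d\tau$. The proof of Lemma~\ref{lem:Horizontal} applies unchanged, because $\rho_i$ and $\rho_i^E$ are independent of $\tau$. Hence
$$\ch_\Xi(\alpha)=j(\widetilde\Theta)\ ,\qquad\widetilde\Theta=\Theta'+d\tau\wedge\Theta''\ ,\qquad\text{with }\ \Theta',\Theta''\in\A(P)\otimes R[\tau]\ .$$
By (d$_2$), the form $\Theta'$ is the Chern character computed with $\tau$ as a parameter. In particular, $\Theta'|_{\tau=0}=\Theta$. We put $\Theta_\gamma:=\Theta'|_{\tau=1}$.

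Let $\tilde\partial:=\partial+d\tau\,\frac{\partial}{\partial\tau}$. By Lemma~\ref{lem:Cycle} and Lemma~\ref{lem:Kapranov}~(2), we have
$$\tilde\partial\,\widetilde\Theta=0\qquad\text{and}\qquad\big(\db+[\tilde\partial,\iota_{\gamma_\tau}]\big)\widetilde\Theta=0\ .$$
Formula~\eqref{eq:Conj}, applied on $P\times\CC$, shows that $e^{\iota_{\gamma_\tau}/u}\,\widetilde\Theta$ is killed by $\db+u\tilde\partial$. The coefficient of $d\tau$ in this equation reads
$$u\,\frac{\partial}{\partial\tau}\big(e^{\iota_{\gamma_\tau}/u}\,\Theta'\big)=D\big(e^{\iota_{\gamma_\tau}/u}\,\Theta''\big)\ .$$
Both sides are polynomial in $\tau$. Integrating from $0$ to $1$ gives the first assertion. It implies that $D_\gamma\Theta_\gamma=0$, by \eqref{eq:Conj}, and that $\pi(\Theta)=\pi(e^{\iota_\gamma/u}\Theta_\gamma)$. So $\pi(\Theta)\in\E_\gamma$.
\end{proof}

\section{From Fourier--Mukai kernels to Frobenius manifolds}

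We apply Theorem~\ref{thm:Hodge} to a complex on a product. This gives a numerical criterion for a kernel to preserve generalized periods, which the kernel of an equivalence satisfies. The consequences for BV-algebras and for Mirror Symmetry close the paper.

\subsection{Transport of the Hodge filtration}

Let $X$ and $Y$ be Calabi--Yau manifolds of dimension $n$. We equip $P=X\times Y$ with a product K\"ahler metric, and we let $E$ be a complex on $P$ as in Section~3. Its Mukai form defines a degree-preserving map
$$\varphi:\HO(X)\to\HO(Y)\ ,\qquad \varphi(x):=\pi\int_Xx\wedge\Theta\ .$$
Exchanging the factors gives a map $\varphi':\HO(Y)\to\HO(X)$.

For a polyvector field $\gamma$ with components $\gamma_p$ in $\Lambda^pT$, we put $\gamma^\op:=\sum(-1)^{p-1}\gamma_p$. The bracket lowers $p$ by one, so this operation preserves Maurer--Cartan elements. Polyvector fields coming from different factors have zero bracket. Hence two Maurer--Cartan elements $\gamma_1$ on $X$ and $\gamma_2$ on $Y$, over the same test algebra, give a Maurer--Cartan element $\gamma_1^\op+\gamma_2$ on $P$.

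\begin{lemma}\label{lem:Transport}
If $E$ deforms along $\gamma_1^\op+\gamma_2$, then $\varphi(\E_{\gamma_1})\subset\E_{\gamma_2}$.
\end{lemma}

\begin{proof}
Contraction with a vector field of type $(1,0)$ on $X$ is an odd derivation, whose image has no component of top holomorphic degree along $X$. So it is skew-adjoint, in the graded sense, for the pairing $\int_Xx\wedge x'$. Multiplication by a form or by an element of $R$ is self-adjoint. All these operators commute in the graded sense. It follows that the adjoint of $\iota_{\gamma_1}$ is $-\iota_{\gamma_1^\op}$.

Let $\gamma:=\gamma_1^\op+\gamma_2$, let $\Theta_\gamma$ be given by Theorem~\ref{thm:Hodge}, and let $x\in\A(X)\otimes R[u]$ be $D_{\gamma_1}$-closed. By adjunction,
$$\int_X\big(e^{\iota_{\gamma_1}/u}x\big)\wedge\big(e^{\iota_\gamma/u}\Theta_\gamma\big)=e^{\iota_{\gamma_2}/u}\,x'\ ,\qquad\text{where }\ x':=\int_Xx\wedge\Theta_\gamma\ \in\ \A(Y)\otimes R[u]\ .$$
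The two factors on the left are $D$-closed. They are $D$-cohomologous to $\pi(e^{\iota_{\gamma_1}/u}x)$ and to $\Theta$ respectively. The operator $D$ is a derivation and commutes with $\int_X$. So the left-hand side is $D$-closed, and its image under $\pi$ is $\varphi(\pi(e^{\iota_{\gamma_1}/u}x))$. By \eqref{eq:Conj}, the element $x'$ is $D_{\gamma_2}$-closed, so this image lies in $\E_{\gamma_2}$.
\end{proof}

\subsection{A numerical criterion}

The part of degree $-n$ of $\HO(Y)$ is spanned by $\Omega_Y$. So $\varphi(\Omega_X)=c\,\Omega_Y$ for a constant $c$. When $c\ne0$, we let
$$\psi:\HT(X)\to\HT(Y)$$
be the map $c^{-1}\varphi$, read through the identifications of Section~\ref{subsec:BK}. It preserves degrees, it satisfies $\psi(1)=1$, and it does not depend on the scaling of the volume forms.

\begin{prop}\label{prop:Criterion}
Suppose that $\varphi(\Omega_X)\neq0$ and that $\dim\Ext^\bullet(E,E)\le\dim\HT(Y)$. Then
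$$\psi J_X(t)=J_Y(\psi t)\ .$$
\end{prop}

\begin{proof}
We first show that $\chi$ induces a bijection $\HT(Y)\to\Ext^\bullet(E,E)$. Let $b$ be a homogeneous element of the kernel. Then $E$ deforms along $\epsilon b=0^\op+\gamma_Y(\epsilon b)$. By Lemma~\ref{lem:Transport}, the element $1=\psi(1)$ lies in $\E_{\gamma_Y(\epsilon b)}$. By Proposition~\ref{prop:J}~(2), it is equal to $J_Y(\epsilon b)=1+\epsilon b\,u^{-1}$. Hence $b=0$. So the map is injective, and it is bijective by the hypothesis on dimensions.

Let $t^i$ be the flat coordinates of $X$, and let $R_N:=\CC[[t^i]]/(t^i)^{N+1}$, with maximal ideal $\m_N$. We claim that there is an element $s\in\HT(Y)\otimes\m_N$ of degree $2$ such that $E$ deforms along
$$\gamma_X(t)^\op+\gamma_Y(s)\ .$$
This is clear for $N=0$. Given $s$ and a deformation $a$ over $R_N$, lift them arbitrarily to $R_{N+1}$, and let $I$ be the kernel of $R_{N+1}\to R_N$. By Lemma~\ref{lem:Obstruction}~(1), the curvature of the lift has a class of degree $2$ in $\Ext^\bullet(E,E)\otimes I$. By the first step, it is the class of $-\chi(\sigma)$ for some $\sigma\in\HT(Y)\otimes I$ of degree $2$. We have $\gamma_Y(s+\sigma)=\gamma_Y(s)+\sigma$. So, by Lemma~\ref{lem:Obstruction}~(2), replacing $s$ by $s+\sigma$ makes the curvature a coboundary, and a correction of $a$ then makes it zero. This proves the claim.

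By Lemma~\ref{lem:Transport}, the element $\psi J_X(t)$ lies in $\E_{\gamma_Y(s)}$. It has the form $1+O(u^{-1})$, so it is equal to $J_Y(s)$ by Proposition~\ref{prop:J}~(2). Comparing the coefficients of $u^{-1}$ gives $s=\psi t$. Since $N$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The kernel of an equivalence}

Let $\Db(X,\beta_X)\simeq\Db(Y,\beta_Y)$ be an equivalence between the twisted derived categories of two Calabi--Yau manifolds. It commutes with the Serre functors, so $X$ and $Y$ have the same dimension $n$. By \cite{Orl97, CS07}, it is a Fourier--Mukai transform. Its kernel is twisted by $\beta_X^{-1}\boxtimes\beta_Y$, and it is invertible for the convolution of kernels. Brauer classes are torsion, so they are represented by cocycles with values in the roots of unity. The kernel is then represented by a bounded complex $E$ of twisted vector bundles \cite{Cal00}, to which the previous sections apply.

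\begin{lemma}\label{lem:Kernel}
The kernel of an equivalence satisfies the two hypotheses of Proposition~\ref{prop:Criterion}. It also satisfies them with $X$ and $Y$ exchanged.
\end{lemma}

\begin{proof}
Exchanging the factors preserves the invertibility of a kernel. So it suffices to prove the first assertion.

Convolution with $E$ identifies $\Ext^\bullet(E,E)$ with the self-extensions of the structure sheaf of the diagonal in $Y\times Y$. Their local-to-global spectral sequence starts from $H^q(Y,\Lambda^pT_Y)$, with or without a twist. This gives $\dim\Ext^\bullet(E,E)\le\dim\HT(Y)$.

The form $\varphi(\Omega_X)$ involves only the component of $\Theta$ which has type $(0,n)$ along $X$ and type $(n,0)$ along $Y$. We claim that only $\V_0$ contributes to this component of
$$\Theta=\sum_k\frac1{k!}\,\V_k\big(\xi,\ldots,\xi;c(\alpha_0)\big)\Big|_{y=0}\ .$$
The metric is a product, so $\xi=\xi_X+\xi_Y$. The term $\xi_Y$ has type $(0,1)$ along $Y$, so it does not contribute. Now grade all formal objects by their weight under the scaling of the fibre coordinates along $X$. The maps $\V_k$ preserve this weight by (d$_1$), and our component has weight zero. The chain $c(\alpha_0)$ has non-negative weights. The field $\xi_X$ has positive weights, since it vanishes to order two. So $\xi_X$ does not contribute either, which proves the claim.

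By Lemma~\ref{lem:Kapranov}~(1), the form $d\alpha_0|_{y=0}$ is the Atiyah cocycle $\sum dz^i\,[\nabla_{\partial/\partial z^i},\db+\delta]$ of $E$. Fix a point $w\in Y$ with local coordinates $w^1,\ldots,w^n$, and let $E_w$ be the restriction of $E$ to $X\times\{w\}$. The restriction of $[\nabla_{\partial/\partial w^i},\db+\delta]$ represents the Kodaira--Spencer class $\kappa_i\in\Ext^1_X(E_w,E_w)$. Since $\V_0(c(\alpha_0))=\str\exp(\pm d\alpha_0)$, the value at $w$ of the holomorphic form $\varphi(\Omega_X)$ is
$$\pm\frac1{n!}\sum_{\nu\in\mathbb S_n}\mathrm{sgn}(\nu)\Big(\int_X\Omega_X\wedge\str(\kappa_{\nu(1)}\cdots\kappa_{\nu(n)})\Big)\,dw^1\wedge\cdots\wedge dw^n\ .$$

The transform from $Y$ to $X$ with kernel $E$ is an equivalence, and it sends the skyscraper sheaf $\Oo_w$ to $E_w$. On $\Ext^1(\Oo_w,\Oo_w)=T_wY$, it induces the Kodaira--Spencer map, see \cite[Section~4]{Bri99}. Hence $\Ext^\bullet_X(E_w,E_w)$ is the exterior algebra on the $\kappa_i$, and the product $\kappa_1\cdots\kappa_n$ spans $\Ext^n_X(E_w,E_w)$. The trace $\Ext^n_X(E_w,E_w)\to H^n(X,\Oo_X)$ is Serre dual to the unit $\CC\to\Hom(E_w,E_w)$, so it is not zero. Therefore $\varphi(\Omega_X)\ne0$.
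\end{proof}

\begin{thm}\label{thm:Main}
Let $X$ and $Y$ be Calabi--Yau manifolds with Brauer classes $\beta_X$ and $\beta_Y$, such that $\Db(X,\beta_X)\simeq\Db(Y,\beta_Y)$. For every holomorphic volume form on $X$, there is one on $Y$ for which
$$\psi:\HT(X)\to\HT(Y)$$
is an isomorphism of Barannikov--Kontsevich Frobenius manifolds. It also identifies the generalized periods and the semi-infinite Hodge filtrations.
\end{thm}

\begin{proof}
Lemma~\ref{lem:Kernel} and Proposition~\ref{prop:Criterion} give $\psi J_X(t)=J_Y(\psi t)$. In particular, $\psi$ is a morphism of algebras, by Proposition~\ref{prop:J}~(3) at $t=0$.

Lemma~\ref{lem:Kernel} also gives $\varphi'(\Omega_Y)\neq0$, that is, $\int_P\overline\Omega_X\wedge\Theta\wedge\Omega_Y\ne0$. So $\varphi(\overline\Omega_X)\ne0$, which means that $\psi$ is not zero on the line $\HT^{2n}(X)$. Every non-zero graded ideal of the Frobenius algebra $\HT(X)$ contains this line. Hence $\psi$ is injective. Exchanging $X$ and $Y$ gives $\dim\HT(Y)\le\dim\HT(X)$, so $\psi$ is bijective.

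The linear forms $\varepsilon_Y\circ\psi$ and $\varepsilon_X$ are non-zero and are supported on the same line. After rescaling $\Omega_Y$, they are equal. So both conditions in \eqref{eq:Iso} hold. The assertion on the filtrations follows from Proposition~\ref{prop:J}~(1).
\end{proof}

\subsection{The cohomological Fourier--Mukai transform}\label{subsec:Explicit}

So far, we have not used the value of any graph weight. To identify $\Theta$, we need the computation of the wheels, see \cite[Section~7]{CRVdB12} and \cite[Section~3]{CFW11}. It states that, when the Maurer--Cartan element $\Xi$ is a vector field,
$$\V^\Xi=\det\Big(\frac{M/2}{\sinh(M/2)}\Big)^{1/2}\wedge\V_0\ ,\qquad\text{where }\ M^i_k:=d\,\frac{\partial\Xi^i}{\partial y^k}\ .$$

\begin{prop}\label{prop:Mukai}
Let $E$ be the kernel of an equivalence $\Db(X)\simeq\Db(Y)$, and let $\Phi^H:\HO(X)\to\HO(Y)$ be the correspondence given by the Mukai vector $v(E)=\ch(E)\sqrt{\td(X\times Y)}$. Let $\psi^H:\HT(X)\to\HT(Y)$ be the multiple of $\Phi^H$ which preserves the unit. Then $\psi^H$ is an isomorphism of Frobenius manifolds, for a suitable scaling of the volume forms.
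\end{prop}

\begin{proof}
For $\Xi=\xi$, the matrix $M$ at $y=0$ is the curvature of $T_P$ up to sign, by Lemma~\ref{lem:Kapranov}~(1). Since $c_1(P)=0$, the formula above shows that $\Theta$ represents $\sum_k\lambda^kv_k(E)$, where $v_k(E)$ is the component of type $(k,k)$ and where $\lambda=\pm2\pi\sqrt{-1}$. Let $S$ multiply $H^q(\Lambda^pT)$ by $\lambda^p$. Then $\psi^H=S\psi S^{-1}$.

The recursion defining $\gamma$ shows that the $k$-linear part of $J_2$ lowers the total polyvector degree by $k-2$. So conjugation by $S$ multiplies this part by the same power of $\lambda$ on $X$ and on $Y$. Since $\psi$ intertwines these $k$-linear parts, so does $\psi^H$. Hence it preserves the products, by Proposition~\ref{prop:J}~(3). The traces are matched as in Theorem~\ref{thm:Main}.
\end{proof}

\subsection{The homotopy type of the BV-algebra}

Let $BV/\Delta$ be the dg operad whose algebras are dg BV-algebras with a homotopy trivialization of $\Delta$. A.~Khoroshkin, N.~Markarian and S.~Shadrin \cite{KMS13} constructed a quasi-isomorphism of operads
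$$HyperCom\xrightarrow{\ \sim\ }BV/\Delta\ .$$
The homotopy $h$ trivializes $\Delta$ on $\PV(X)$, which thereby becomes a dg hypercommutative algebra. The operations induced on $\HT(X)$ are the Taylor coefficients of the Barannikov--Kontsevich product, see \cite{DCV13, KMS13, CH23}. The main theorem of \cite{CH23} states that this dg hypercommutative algebra is formal for every compact Calabi--Yau manifold. As in these references, units are not part of the structure.

\begin{thm}\label{thm:BV}
Under the hypotheses of Theorem~\ref{thm:Main}, the algebras $\PV(X)$ and $\PV(Y)$ are connected by a zig-zag of quasi-isomorphisms of $BV/\Delta$-algebras. In particular, they are so connected as dg BV-algebras.
\end{thm}

\begin{proof}
By formality and by Theorem~\ref{thm:Main}, there are isomorphisms
$$\PV(X)\cong\HT(X)\cong\HT(Y)\cong\PV(Y)$$
in the homotopy category of dg hypercommutative algebras. Restriction along a quasi-isomorphism of operads is an equivalence of homotopy categories \cite[Theorem~4.7.4]{Hin97}. So $\PV(X)$ and $\PV(Y)$ are isomorphic in the homotopy category of $BV/\Delta$-algebras. It remains to restrict along $BV\to BV/\Delta$.
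\end{proof}

\subsection{Application to Mirror Symmetry}

\begin{cor}
The Barannikov--Kontsevich Frobenius manifold, up to the scale of its metric, and the homotopy type of the dg BV-algebra of polyvector fields are the same for
\begin{enumerate}
\item two Calabi--Yau manifolds related by a standard flop;
\item two smooth Calabi--Yau complete intersections which are multiple mirrors covered by \cite{FK17};
\item two Calabi--Yau manifolds linked by a chain of twisted derived equivalences, where the Brauer class may be changed at each step.
\end{enumerate}
Moreover, the group of autoequivalences of $\Db(X)$ acts on $\HT(X)$ by linear maps which preserve the unit and the product $\circ$, and which preserve the metric up to a scalar.
\end{cor}

\begin{proof}
In the first two cases, the manifolds are derived equivalent by \cite{BO95} and \cite{FK17}. Theorems~\ref{thm:Main} and~\ref{thm:BV} then apply. In the third case, we apply them to each step; the structures being compared do not involve the Brauer classes. The last assertion follows from Proposition~\ref{prop:Mukai}, since cohomological Fourier--Mukai transforms are compatible with composition.
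\end{proof}

\begin{remarks}$\ $
\begin{itemize}
\item[$\diamond$] Barannikov \cite{Bar99, Bar01} attaches a Frobenius manifold to each suitable subspace opposite to the semi-infinite Hodge filtration. The one of \cite{BK98} comes from complex conjugation, whereas curve counts are read from a limiting weight filtration. Theorem~\ref{thm:Main} identifies the whole families $\E_{\gamma(t)}$, so it is not tied to the first choice.
\item[$\diamond$] In case (3), the categories $\Db(X)$ and $\Db(Y)$ need not be equivalent. So the result says more than the Morita invariance of a categorical construction would.
\item[$\diamond$] The proof of Theorem~\ref{thm:Main} uses the equivalence only through Lemma~\ref{lem:Kernel}. To compare two birational Calabi--Yau manifolds, it would therefore be enough to find one complex on their product which satisfies the hypotheses of Proposition~\ref{prop:Criterion} in both directions. We do not know whether such a complex always exists.
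\end{itemize}
\end{remarks}

\begin{thebibliography}{CRVdB12}

\bibitem[ABP13]{ABP13}
D.~Arinkin, J.~Block, and T.~Pantev, \emph{$*$-quantizations of Fourier--Mukai transforms}, Geom. Funct. Anal. \textbf{23} (2013), 1403--1482.

\bibitem[ADM16]{ADM16}
N.~Addington, W.~Donovan, and C.~Meachan, \emph{Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences}, J. Lond. Math. Soc. (2) \textbf{93} (2016), 846--865.

\bibitem[Bar99]{Bar99}
S.~Barannikov, \emph{Generalized periods and mirror symmetry in dimensions $n>3$}, \texttt{arXiv:math/9903124} (1999).

\bibitem[Bar01]{Bar01}
S.~Barannikov, \emph{Quantum periods. I. Semi-infinite variations of Hodge structures}, Internat. Math. Res. Notices (2001), no.~23, 1243--1264.

\bibitem[BC09]{BC09}
L.~Borisov and A.~C\u{a}ld\u{a}raru, \emph{The Pfaffian--Grassmannian derived equivalence}, J. Algebraic Geom. \textbf{18} (2009), 201--222.

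\bibitem[BF03]{BF03}
R.-O.~Buchweitz and H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. \textbf{137} (2003), 135--210.

\bibitem[BK98]{BK98}
S.~Barannikov and M.~Kontsevich, \emph{Frobenius manifolds and formality of Lie algebras of polyvector fields}, Internat. Math. Res. Notices (1998), no.~4, 201--215.

\bibitem[BO95]{BO95}
A.~Bondal and D.~Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, \texttt{arXiv:alg-geom/9506012} (1995).

\bibitem[Bri99]{Bri99}
T.~Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. \textbf{31} (1999), 25--34.

\bibitem[C\u{a}l00]{Cal00}
A.~C\u{a}ld\u{a}raru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds}, Ph.D. thesis, Cornell University, 2000.

\bibitem[CFW11]{CFW11}
A.S.~Cattaneo, G.~Felder, and T.~Willwacher, \emph{The character map in deformation quantization}, Adv. Math. \textbf{228} (2011), 1966--1989.

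\bibitem[CH23]{CH23}
J.~Cirici and G.~Horel, \emph{Formality of hypercommutative algebras of K\"ahler and Calabi--Yau manifolds}, \texttt{arXiv:2302.08492} (2023).

\bibitem[CRVdB12]{CRVdB12}
D.~Calaque, C.A.~Rossi, and M.~Van den Bergh, \emph{C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}, Ann. of Math. (2) \textbf{176} (2012), 865--923.

\bibitem[CS07]{CS07}
A.~Canonaco and P.~Stellari, \emph{Twisted Fourier--Mukai functors}, Adv. Math. \textbf{212} (2007), 484--503.

\bibitem[DCV13]{DCV13}
G.C.~Drummond-Cole and B.~Vallette, \emph{The minimal model for the Batalin--Vilkovisky operad}, Selecta Math. (N.S.) \textbf{19} (2013), 1--47.

\bibitem[Dol06]{Dol06}
V.~Dolgushev, \emph{A formality theorem for Hochschild chains}, Adv. Math. \textbf{200} (2006), 51--101.

\bibitem[FK17]{FK17}
D.~Favero and T.L.~Kelly, \emph{Proof of a conjecture of Batyrev and Nill}, Amer. J. Math. \textbf{139} (2017), 1493--1520.

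\bibitem[GPS15]{GPS15}
S.~Ganatra, T.~Perutz, and N.~Sheridan, \emph{Mirror symmetry: from categories to curve counts}, \texttt{arXiv:1510.03839} (2015).

\bibitem[Hin97]{Hin97}
V.~Hinich, \emph{Homological algebra of homotopy algebras}, Comm. Algebra \textbf{25} (1997), 3291--3323.

\bibitem[Huy06]{Huy06}
D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[Kap99]{Kap99}
M.~Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. \textbf{115} (1999), 71--113.

\bibitem[KMS13]{KMS13}
A.~Khoroshkin, N.~Markarian, and S.~Shadrin, \emph{Hypercommutative operad as a homotopy quotient of BV}, Comm. Math. Phys. \textbf{322} (2013), 697--729.

\bibitem[KO68]{KO68}
N.M.~Katz and T.~Oda, \emph{On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. \textbf{8} (1968), 199--213.

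\bibitem[Kon95]{Kon95}
M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, pp.~120--139.

\bibitem[Kon03]{Kon03}
M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem[Man99]{Man99}
Yu.I.~Manin, \emph{Frobenius manifolds, quantum cohomology, and moduli spaces}, Amer. Math. Soc. Colloq. Publ., vol.~47, 1999.

\bibitem[Man19]{Man19}
L.~Manivel, \emph{Double spinor Calabi--Yau varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019).

\bibitem[MS09]{MS09}
E.~Macr\`i and P.~Stellari, \emph{Infinitesimal derived Torelli theorem for K3 surfaces}, with an appendix by S.~Mehrotra, Int. Math. Res. Not. (2009), no.~17, 3190--3220.

\bibitem[Orl97]{Orl97}
D.~Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. \textbf{84} (1997), 1361--1381.

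\bibitem[Per26]{Per26}
A.~Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, \texttt{arXiv:2604.00511} (2026).

\bibitem[Pri24]{Pri24}
J.P.~Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[Sho03]{Sho03}
B.~Shoikhet, \emph{A proof of the Tsygan formality conjecture for chains}, Adv. Math. \textbf{179} (2003), 7--37.

\bibitem[Tak15]{Tak15}
A.~Takahashi, \emph{From Calabi--Yau dg categories to Frobenius manifolds via primitive forms}, \texttt{arXiv:1503.09099} (2015).

\bibitem[Tod09]{Tod09}
Y.~Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. \textbf{81} (2009), 197--224.

\bibitem[Tu24]{Tu24}
J.~Tu, \emph{A remark on the B-model comparison of Hodge structures}, \texttt{arXiv:2404.13805} (2024).

\bibitem[Wil11]{Wil11}
T.~Willwacher, \emph{Formality of cyclic chains}, Int. Math. Res. Not. (2011), no.~17, 3939--3956.

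\end{thebibliography}

\end{document}
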